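\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fo}{\mathfrak o}
\newcommand{\Res}{\operatorname*{Res}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark*}{Remark}
\setlist[enumerate]{leftmargin=*,label=\rm(\arabic*)}

\title{Irrationality of Non-Critical Hecke $L$-Values\\ and of Jacobi--Eichler Integrals}
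\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove analogues of the Ball--Rivoal theorem for elliptic curves. By a theorem of Damerell, the critical Hecke $L$-values of an imaginary quadratic field become algebraic after division by a period. We show that the non-critical values, normalized in the same way, span an infinite-dimensional space over $\Q$, with a power lower bound. In particular, infinitely many normalized non-critical $L$-values of CM newforms are irrational. We obtain a similar result for the Eichler integrals in Ramanujan's formula for $\zeta(2k+1)$, and for their Jacobi analogues, at every algebraic point of every elliptic curve over $\overline\Q$.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

The closest known substitute at odd integers for Euler's evaluation of $\zeta(2k)$ is a formula of Ramanujan. To state it, let $\tau\in\mathbb H$ and $z\in\C$ have imaginary parts $v$ and $y$ with $0\le y<v$, and put $q:=e^{2\pi i\tau}$. Following Bringmann, Gupta, and Pandey \cite{BGP}, consider the \emph{Jacobi--Eichler integrals}
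\[
\cE_{2-a}(z;\tau):=\sum_{n\in\Z\setminus\{0\}}\frac{e^{2\pi inz}}{n^{a-1}(1-q^n)},
\qquad\text{so that}\qquad
\cE_{-2k}(0;\tau)=\zeta(2k+1)+2\sum_{n\ge1}\frac{q^n}{n^{2k+1}(1-q^n)}.
\]
Ramanujan's formula (see \cite{BS}) says that, for $k\ge1$,
\begin{equation}\label{eq:Ram}
\cE_{-2k}(0;\tau)-\tau^{2k}\cE_{-2k}\left(0;-\tfrac1\tau\right)
=(2\pi i)^{2k+1}\sum_{n=0}^{k+1}\frac{B_{2n}B_{2k+2-2n}}{(2n)!(2k+2-2n)!}\tau^{2n-1}.
\end{equation}

Much of the interest in \eqref{eq:Ram} comes from the arithmetic of its terms. Ap\'ery \cite{Ap} proved that $\zeta(3)$ is irrational, and Fauzan \cite{Fa} recently posted a proof for $\zeta(5)$. Ball and Rivoal \cite{BR} showed that the odd zeta values up to $\zeta(s)$ span a space of dimension $\gg\log s$ over $\Q$. Fischler \cite{Fi} improved this to $\gg\sqrt{s/\log s}$; see \cite{FLSZ} for the number of irrational values. Less is known about the Eichler integrals. Gun, Murty, and Rath \cite{GMR} deduced transcendence results from \eqref{eq:Ram}, but these concern a combination of the values at $\tau$ and $-1/\tau$.

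It is shown in \cite{BGP} that, for $a\ge3$, the function $\cE_{2-a}$ completes to a harmonic Maass--Jacobi form $\widehat\cE_{2-a}$, which is a constant multiple of the Kronecker--Eisenstein series
\begin{equation}\label{eq:KE}
v^{a-1}\sum_{(m,n)\ne(0,0)}\frac{e^{2\pi i\left(mz-(m\tau+n)\frac yv\right)}}{(m\tau+n)(m\overline\tau+n)^{a-1}}.
\end{equation}
In this paper, we prove theorems of Ball--Rivoal type both for the series obtained from these completions and for their holomorphic parts.

We begin with the completions. Call a lattice $\Lambda\subset\C$ \emph{algebraic} if $g_2(\Lambda),g_3(\Lambda)\in\overline\Q$, and put $c:=\pi/\operatorname{area}(\C/\Lambda)$. Call $\chi:\Lambda\to\overline\Q$ \emph{periodic} if it is constant on the cosets of some $N\Lambda$. The \emph{Eisenstein--Kronecker numbers} are
\[
e_{a,b}(\chi):=c^{-b}\sum_{\lambda\in\Lambda\setminus\{0\}}\frac{\chi(\lambda)}{\lambda^a\overline\lambda^{\,b}}\qquad(a,b\in\Z,\ a+b\ge3).
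\]
For $a,b\ge1$, these sums arise by specializing \eqref{eq:KE} to torsion points and applying the Maass raising operator repeatedly. If $\Lambda$ has complex multiplication (CM), then they are linear combinations of values of Hecke $L$-functions. Damerell \cite{Da} proved that in this case $e_{a,b}(\chi)$ is algebraic in the critical range $b\le0<a$. In the non-critical range $a,b\ge1$, the $L$-values are regulators by work of Bloch \cite{Bl} and Deninger \cite{De}. Our main result concerns this range.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be an algebraic lattice with CM, and let $\chi:\Lambda\to\overline\Q$ be periodic and not identically zero. There is a constant $C>1$ such that, for all integers $s\ge t\ge2$,
\[
\dim_\Q\operatorname{Span}_\Q\big(\{1\}\cup\{e_{a,b}(\chi):\ s\le a\le Cs,\ t\le b\le Ct\}\big)\ \ge\ \frac1C\left(\frac t{\log s}\right)^{\frac14}.
\]
\end{theorem}

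As an application, let $E/\Q$ be an elliptic curve with CM, with real period $\Omega$ and Hecke character $\psi$. Then $L(\psi^k,\cdot)$ is the $L$-function of a newform of weight $k+1$, and the number
\[
L^*(k,m):=\frac{L(\psi^k,m)}{\pi^{m-k}\,\Omega^k}
\]
is algebraic at the critical integers $1\le m\le k$.

\begin{corollary}\label{cor:L}
As $s\to\infty$, the numbers $L^*(k,m)$ with $1\le k<m\le s$ span a space of dimension $\gg(s/\log s)^{1/4}$ over $\Q$. Moreover, for some constant $C$, infinitely many of the numbers $L^*(k,m)$ with $k<m\le k+C\log k$ are irrational.
\end{corollary}

We next turn to the holomorphic parts, for which CM is not needed. Let $\eta$ be the Dedekind eta function. We call $(z,\tau)$ an \emph{algebraic point} if $j(\tau)$ is algebraic and either $z=0$ or $\wp(z;\tau)/(\pi^2\eta(\tau)^4)$ is algebraic. At such a point with $z\ne0$, the numbers $\eta(\tau)^{-4k}\cE_{2k}(z;\tau)$ are algebraic for $k\ge2$. Negative weights behave differently.

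\begin{theorem}\label{thm:Eichler}
Let $(z,\tau)$ be an algebraic point with $0\le y<v$, and let $\varepsilon>0$. As $s\to\infty$, we have
\[
\dim_\Q\operatorname{Span}_\Q\big\{\eta(\tau)^{4k}\cE_{-2k}(z;\tau):\ 1\le k\le s\big\}\gg s^{\frac1{10}-\varepsilon}.
\]
For $(z,\tau)=(0,i)$, the same bound holds with $k$ restricted to even integers.
\end{theorem}

At $\tau=i$, formula \eqref{eq:Ram} evaluates $\sum_{n\ge1}\coth(\pi n)n^{-4k-3}$ but says nothing about the exponents $4k+1$. Theorem \ref{thm:Eichler} shows that infinitely many of the numbers
\[
\left(\frac{\Gamma(1/4)^8}{\pi^6}\right)^k\sum_{n\ge1}\frac{\coth(\pi n)}{n^{4k+1}}\qquad(k\ge1)
\]
are irrational.

\begin{remark*}
The period conjecture predicts much more, but we know of no earlier unconditional irrationality theorem for normalized non-critical $L$-values of cusp forms. Like the theorem of Ball and Rivoal, our results do not single out a particular irrational value.
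\end{remark*}

The plan of the proofs is that of Fischler \cite{Fi}: we construct linear forms by the box principle and show that they are non-degenerate by a zero estimate. The count of denominators in Lemma \ref{lem:mod} and the form of hypothesis (3) in Proposition \ref{prop:crit} also come from \cite{Fi}. The use of an algebraic local parameter to avoid factorials is due to Chudnovsky \cite{Ch}.

In the elliptic case, the linear forms also contain about $s$ powers of the transcendental number $c$. We absorb these into the coefficients, as in Gel'fond's method \cite{Ge}, so the forms must be much smaller than in \cite{Fi}. We obtain them as regularized integrals over $\C/\Lambda$, of the kind studied by Li and Zhou \cite{LZ}. After its poles are cleared, such an integrand has Fourier coefficients with Gaussian decay, so few conditions suffice to make it small. The zero estimate then involves two variables, and Shidlovsky's lemma does not apply. We replace it by a topological argument, combined with Skoda's division theorem as used by Ein and Lazarsfeld \cite{EL}. For Theorem \ref{thm:Eichler}, the gain comes instead from smallness at many multiples of a period, which we exploit in the manner of Roy \cite{Roy}.

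Section \ref{sec:prelim} collects the facts that we need about elliptic functions, denominators, and multiplier ideals, and Section \ref{sec:crit} gives a criterion for linear independence. The regularized integrals are studied in Section \ref{sec:reg} and the zero estimate in Section \ref{sec:zero}. We prove Theorem \ref{thm:main} and Corollary \ref{cor:L} in Section \ref{sec:main}, and Theorem \ref{thm:Eichler} in Section \ref{sec:Eichler}. Section \ref{sec:end} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Elliptic functions}
Let $\Lambda$ be an algebraic lattice with Weierstrass functions $\wp$ and $\sigma$. Put $E:=\C/\Lambda$, $X:=\wp(w)$, $Y:=\frac12\wp'(w)$, and $D:=\frac d{dw}$. Replacing $\Lambda$ by $\frac1N\Lambda$ changes the numbers that we study only by rational factors. Thus we may assume that $g_2/4$ and $g_3/4$ lie in the ring of integers $\fo_K$ of a number field $K\subset\C$. The ring $\cO:=K[X,Y]$ has a basis $p_0,p_2,p_3,\dots$, where $p_m$ is the monomial $X^i$ or $X^iY$ with a pole of order $m$ at $0$. Comparing pole orders gives
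\begin{equation}\label{eq:dR}
\cO=D\cO\oplus K\oplus KX.
\end{equation}

There is a constant $G$ such that $\theta(w):=e^{-Gw^2/2}\sigma(w)$ and $Z:=\theta'/\theta$ satisfy
\begin{equation}\label{eq:theta}
\theta(w+\lambda)=\pm e^{c\overline\lambda\left(w+\frac\lambda2\right)}\theta(w),\qquad Z(w+\lambda)=Z(w)+c\overline\lambda\qquad(\lambda\in\Lambda).
\end{equation}
Thus $Z^*(w):=Z(w)-c\overline w$ is $\Lambda$-periodic. The characters of $E$ are $\langle w,\lambda\rangle:=e^{c(w\overline\lambda-\overline w\lambda)}$ with $\lambda\in\Lambda$. By Schneider \cite{Sch}, both $\lambda$ and $(G\lambda+c\overline\lambda)/\lambda$ are transcendental for $\lambda\in\Lambda\setminus\{0\}$.

Assume for the rest of this subsection that $\Lambda$ has CM. Then $G$ is algebraic, and so is $Z^*(z)$ for each non-zero torsion point $z$ (see \cite[Chapter VI]{We}). We may assume that $G\in\fo_K$. The lattice $\overline\Lambda$ is algebraic and $(\lambda/\overline\lambda)\overline\Lambda$ is commensurable with $\Lambda$, so $\lambda/\overline\lambda$ is algebraic. Hence \emph{$c$ is transcendental}.

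Extend $D$ to $\cO[U]$ by $DU:=Z'=-X-G$. Define $f_a\in\cO[U]$ by
\[
\sum_{a\ge0}f_ax^{a-1}:=\frac{\theta(w+x)}{\theta(w)\theta(x)}e^{x(U-Z(w))}
=\frac{e^{xU}}{\theta(x)}\exp\Bigg(\sum_{k\ge2}Z^{(k-1)}(w)\frac{x^k}{k!}\Bigg).
\]
These are the coefficients of the Kronecker function (see e.g. \cite{BL}). We have $f_0=1$, $f_1=U$, and $\partial f_a/\partial U=f_{a-1}$, where $f_a:=0$ for $a<0$.

\begin{lemma}\label{lem:f}
Let $a\ge1$.
\begin{enumerate}
\item After the substitution $U=Z(w)+V$, the principal part of $f_a$ at $w=0$ is $\frac{V^{a-1}}{(a-1)!\,w}$.
\item Every element of $\cO[U]$ of degree at most $s$ in $U$ is a $K$-linear combination of $1$ and the $D^kf_b$ with $k\ge0$ and $1\le b\le s+1$.
\item After the substitution $U=Z^*(w)$, the function $f_a$ is integrable on $E$, and bounded if $a\ge2$. Its Fourier series is $-\sum_{\lambda\ne0}\lambda^{-a}\langle w,\lambda\rangle$.
\end{enumerate}
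\end{lemma}
\begin{proof}
(1) The generating function has a simple pole at $w=0$ with residue $e^{xV}$.

(2) By (1), we may subtract such a combination so that no pole remains after the substitution $U=Z+V$. Let the remainder be $\sum_{j\le d}\phi_jU^j$ with $\phi_d\ne0$. Then $\phi_d$ is constant. If $d\ge1$, then $\phi_{d-1}+d\phi_dZ$ has no pole, which is impossible since no element of $\cO$ has a simple pole.

(3) The first claims follow from (1) with $V=-c\overline w$. As distributions, $\partial f_1/\partial\overline w=\pi\delta_0-c$ and $\partial f_{a+1}/\partial\overline w=-cf_a$. Comparing Fourier coefficients gives the series.
\end{proof}

\subsection{Denominators}
The proofs use integers $s\ge t\ge2$ and an integer $n$ that is sufficiently large in terms of $s$. The letter $C$ and implied constants never depend on $s$, $t$, or $n$, unless a subscript says so.

A finite set of elements of $K$, depending on $n$, is \emph{moderate} if it has a common denominator at most $s^{Cn}$ and all conjugates of its elements have modulus at most $s^{Cn}$. A set of polynomials is moderate if the set of their coefficients is. This property is preserved by products of two elements, by sums of $n^{O_s(1)}$ terms, and by multiplication with elements of a finite set independent of $n$. Let $\varpi:=-X/Y$ be the usual local parameter at $0$.

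\begin{lemma}\label{lem:mod}
Let $k,m\ll n$ and $i,j,r\ll s$.
\begin{enumerate}
\item The coefficients of $\varpi^k$ in the functions $p_mZ^iw^j$ form a moderate set.
\item We have $p_mU^j=D^r\phi'+\phi''$, where $\phi',\phi''\in\cO[U]$ have degree at most $j$ and form a moderate set, and the coefficients of $\phi''$ have poles of order at most $2r+j+1$.
\end{enumerate}
If $Z$ and $U$ do not occur, then $\Lambda$ need not have CM.
\end{lemma}
\begin{proof}
Take at most $r$ positive integers which either have sum at most $N$, or are distinct and at most $N$. A prime power $p^e$ divides at most $\min(r,N/p^e)$ of them. Hence their product divides
\begin{equation}\label{eq:lcm}
\prod_{l\le r}\operatorname{lcm}\big(1,\dots,\lfloor N/l\rfloor\big)\le(2r)^{CN}.
\end{equation}

(1) The series $\varpi^2X$, $\varpi^3Y$, and $dw/d\varpi$ are units in $\fo_K[[\varpi]]$ by \cite[Section IV.1]{Si}, and all their conjugates converge near $0$. Thus $w$ and $Z-1/\varpi$ have the form $\sum_{k\ge1}x_k\varpi^k/k$, with $x_k\in\fo_K$ having conjugates at most $C^k$. The claim follows from \eqref{eq:lcm}.

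(2) For a Laurent series $f$ with $f\,dw=\sum_kx_k\varpi^{-k-1}d\varpi$, put $If:=-\sum_{k\ge1}x_k\varpi^{-k}/k$. Then $DIf-f$ has at most a simple pole, so $D^rI^rf-f$ has a pole of order at most $r$. The coefficient of $\varpi^{-k}$ in $If$ is $1/k$ times an integral combination of the coefficients of $\varpi^{-k'}$ in $f$ with $k'>k$, with multipliers of size at most $C^{k'-k}$. By \eqref{eq:lcm}, the matrix of $I^r$ on principal parts of order $\ll n$ is moderate.

Let $f^\natural\in\cO$ be the element without $p_0$-term such that $f-f^\natural$ has at most a simple pole. The coefficients of $X^i$ $(i\ge1)$ and of $X^iY$ $(i\ge0)$ in $f^\natural$ are $-\frac12\Res_0fX^{-i-1}dX$ and $-\frac12\Res_0fX^{-i-1}Y^{-1}dX$. Hence $f\mapsto f^\natural$ also has a moderate matrix.

Now write $p_mU^j=\sum_i\phi_i\cdot(U-Z)^i$, and note that $D(U-Z)=0$. Expand $\sum_i(I^r\phi_i)(U-Z)^i$ in powers of $U$, apply $f\mapsto f^\natural$ to each coefficient, and call the result $\phi'$. By (1), both $\phi'$ and $\phi'':=p_mU^j-D^r\phi'$ are moderate. Since $D$ raises pole orders of coefficients by at most $2$, those of $\phi''$ are at most $\max(r+j,2r+1)$.
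\end{proof}

\subsection{Multiplier ideals}
Let $W$ be a smooth complex projective variety of dimension at most $4$ with $-K_W$ nef. Let $\cL$ be the sheaf of rational functions with poles bounded by an effective ample divisor. Let finitely many $\Phi_i\in H^0(\cL)$, not all zero, generate the subsheaf $\fa\cL$, where $\fa$ is an ideal sheaf. Write $\cJ_m$ for the multiplier ideal of $\fa^m$, so that $\cJ_0=\cO_W$.

\begin{lemma}\label{lem:J}
We have the following.
\begin{enumerate}
\item For $m\ge4$, we have $\fa^m\subset\cJ_m\subset\fa^{m-3}$.
\item For $i>0$ and $k>m\ge0$, we have $H^i(\cJ_m\cL^k)=0$. Hence $\cL^k/\cJ_m\cL^k$ has no higher cohomology, and its global sections lift to $H^0(\cL^k)$.
\item For $k>5$, we have $H^0(\cJ_5\cL^k)\subset\sum_i\Phi_iH^0(\cL^{k-1})$.
\item If a derivation maps $\cL^k$ to $\cL^{k+1}$ for all $k\ge0$, then it maps $\cJ_{m+4}\cL^k$ to $\cJ_m\cL^{k+1}$ for $m\ge4$.
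\end{enumerate}
\end{lemma}
\begin{proof}
The first inclusion in (1) holds by definition, the second is Skoda's theorem, and (2) is Nadel vanishing; see \cite[Sections 9.4 and 9.6]{La}. Five general linear combinations of the $\Phi_i$ generate a reduction of $\fa$. They give the exact Skoda complex \cite[Section 9.6.C]{La}
\[
0\to\cJ_0\cL^{k-5}\to(\cJ_1\cL^{k-4})^{\oplus5}\to\dots\to(\cJ_4\cL^{k-1})^{\oplus5}\to\cJ_5\cL^k\to0.
\]
By (2) it remains exact on global sections, which gives (3). Part (4) follows from (1) and the Leibniz rule.
\end{proof}

\section{A criterion for linear independence}\label{sec:crit}

In this section, $O(1)$ denotes a quantity bounded independently of $n$. For $R=1$, the next lemma is Gel'fond's criterion in bounded degree, and only this case is needed for Theorem \ref{thm:main}. Estimates at many multiples of a number, and the idea of comparing the polynomials $P(aT)$ for primes $a$, are due to Roy \cite{Roy}. We prove the form that we need.

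\begin{lemma}\label{lem:small}
Let $\alpha\in\C$ be transcendental, let $R,d\ge1$ be integers, and let $h,B,\varepsilon>0$. Suppose that for every large $n$ there is a non-zero $P\in\Z[T]$, of degree at most $d$ and height at most $e^{hn}$, with $|P(k\alpha)|\le e^{-Bn}$ for $1\le k\le R$. Then $B\ll_\varepsilon dhR^{\varepsilon-1}$.
\end{lemma}
\begin{proof}
Put $[x,x']:=\log^+|x-x'|^{-1}$, and let $\mathrm m$ be the logarithmic Mahler measure. If $F_1,F_2\in\Z[T]$ are irreducible, possibly equal, then their resultant or discriminant gives
\begin{equation}\label{eq:res}
\sum_{F_1(\beta)=F_2(\beta')=0,\ \beta\ne\beta'}[\beta,\beta']\le\deg(F_1)\,\mathrm m(F_2)+\deg(F_2)\,\mathrm m(F_1)+O(1).
\end{equation}
Let $F\in\Z[T]$ be non-zero of bounded degree, with distinct roots $\beta$ of multiplicities $m_\beta$. Let $x$ run through a fixed finite set, and suppose that the root $\beta_x$ nearest to $x$ tends to $x$ as $n\to\infty$. Then the $\beta_x$ are distinct, and $[x,\beta]\le[\beta_x,\beta]+\log2$. Summing \eqref{eq:res} over pairs of factors of $F$ gives
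\begin{equation}\label{eq:far}
\sum_x\sum_{\beta\ne\beta_x}m_\beta[x,\beta]\le2\deg(F)\,\mathrm m(F)+O(1).
\end{equation}

Fix an integer $J>2/\varepsilon$. Choose sets $\mathcal P_1,\dots,\mathcal P_J$, each consisting of $1$ and of $N-1$ primes at most $R^{1/J}$, with no prime used twice and $N\gg_JR^{1/J}/\log(2R)$. The product set $\mathcal P:=\mathcal P_1\cdots\mathcal P_J$ has $N^J$ elements, all at most $R$. Put $\kappa:=dh/B$. It suffices to derive a contradiction from $\kappa<N^{J-1}/(44J)$.

For $k\in\mathcal P$, let $k\phi(k)$ be a root of $P$ nearest to $k\alpha$, and let $m_k$ be its multiplicity. Call $k$ \emph{good} if $m_k[k\alpha,k\phi(k)]\ge Bn/2$. Since $\sum_\beta m_\beta[k\alpha,\beta]\ge Bn$, inequality \eqref{eq:far} for $F=P$ shows that at most $5\kappa$ elements are not good.

Let $a\ne a'$ lie in $\mathcal P_j$, and let $b\in\prod_{i\ne j}\mathcal P_i$. Suppose that $ab$ and $a'b$ are good and $\phi(ab)\ne\phi(a'b)$. Then $b\phi(ab)$ and $b\phi(a'b)$ are distinct roots of $F:=P(aT)P(a'T)$. One of them contributes at least $Bn/2$ to \eqref{eq:far} at $x=b\alpha$. For given $a,a'$, there are therefore at most $17\kappa$ such $b$.

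Now choose $k,k'\in\mathcal P$ independently and uniformly, and pass from $k$ to $k'$ by changing one factor at a time. With probability at least $1-22J\kappa/N^{J-1}>\frac12$, all elements on the way are good and have the same image under $\phi$. Hence some $\beta$ equals $\phi(k)$ for at least $N^J/2$ good $k$. As $\beta\neq0$, the corresponding numbers $k\beta$ have distinct norms and are pairwise non-conjugate. If $m$ is the least of their multiplicities, then
\[
m\deg\beta\le2dN^{-J},\qquad m\,\mathrm m(\beta)\le2hnN^{-J}+O(1),\qquad m[\alpha,\beta]\ge Bn/2,
\]
where $\mathrm m(\beta)$ refers to the minimal polynomial. Let $\beta',m'$ be the same objects for $n+1$. If $\beta\ne\beta'$, then \eqref{eq:res} gives
\[
Bn/2-O(1)\le mm'[\beta,\beta']\le8dhnN^{-2J}+O(1),
\]
which is false for large $n$. Thus $\beta$ is eventually independent of $n$, and so equals $\alpha$. This is a contradiction.
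\end{proof}

\begin{proposition}\label{prop:crit}
Let $\alpha,R,d,h,B,\varepsilon$ be as in the first sentence of Lemma \ref{lem:small}, with $R\le d$, and let $\xi_1=1,\xi_2,\dots,\xi_\nu\in\C$. Suppose that for every large $n$ there is a matrix $(Q_{g,i})$ over $\fo_K[T]$, with $\nu$ columns, such that:
\begin{enumerate}
\item its entries have degree at most $d$, and all conjugates of their coefficients are at most $e^{hn}$;
\item we have $|\sum_iQ_{g,i}(k\alpha)\xi_i|\le e^{-Bn}$ for every row $g$ and $1\le k\le R$;
\item its kernel in $K(T)^\nu$ contains no vector with first coordinate $1$.
\end{enumerate}
Then $\nu^2\gg_{K,\varepsilon}R^{1-\varepsilon}B/(dh)$.
\end{proposition}
\begin{proof}
By (3), the row space contains $(1,0,\dots,0)$. Let $\Delta$ be a non-zero minor of maximal size. By Cramer's rule, $(\Delta,0,\dots,0)$ is a combination of the rows of this minor whose coefficients are, up to sign, smaller minors. Hence $|\Delta(k\alpha)|\le e^{((\nu-1)h-B)n+O(1)}$. Let $e:=[K:\Q]$. The norm $P\in\Z[T]$ of $\Delta$ has degree at most $e\nu d$ and logarithmic height at most $e\nu hn+O(1)$, and $\log|P(k\alpha)|\le(e\nu h-B)n+O(1)$. If $B\le3e\nu h$, then the claim holds because $R\le d$. Otherwise it follows from Lemma \ref{lem:small}.
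\end{proof}

\section{Regularized integrals and Eisenstein--Kronecker numbers}\label{sec:reg}

In Sections \ref{sec:reg}--\ref{sec:main}, $\Lambda$ and $\chi$ are as in Theorem \ref{thm:main}. Extend $\chi$ by zero outside $\Lambda$, and replace it by $\chi(\lambda)-4\chi(\lambda/2)$. This multiplies $e_{a,b}$ by $1-2^{2-a-b}$. The new function has mean zero, and it is non-zero because $\chi$ is bounded. Thus we may assume that
\[
\chi(\lambda)=\sum_{z\in\mathcal Z}\kappa_z\langle z,\lambda\rangle,
\]
where $\mathcal Z\ne\emptyset$ is a finite set of representatives of distinct non-zero torsion points and $\kappa_z\in\overline\Q^\times$. We enlarge $K$ so that it contains all $\kappa_z$, $\wp(z)$, $\wp'(z)$, $Z^*(z)$ and is stable under complex conjugation.

Objects attached to $\overline\Lambda$ carry a bar, so that for example $\overline\wp(w)=\overline{\wp(\overline w)}$. Put
\[
\cA:=\cO[U_1]\otimes_K\overline\cO[U_2]\otimes_K\C,\qquad
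\partial_1:=D_1-c\frac\partial{\partial U_2},\qquad\partial_2:=D_2-c\frac\partial{\partial U_1},
\]
where $D_i$ is the derivation of the $i$-th factor. Let $\cA(n,s,t)$ be the span of the \emph{monomials} $p_m\overline p_{m'}U_1^iU_2^j$ with $m,m'\le n$, $i\le s$, and $j\le t$. We regard $\Phi\in\cA$ as a function $\Phi(v_1,v_2,U_1,U_2)$ with $(v_1,v_2)\in E\times\overline E$. For $z\in\mathcal Z$, put
\[
\Phi_z(w_1,w_2):=\Phi\big(w_1,\ w_2-\overline z,\ Z(w_1)-cw_2,\ \overline Z(w_2-\overline z)-c(w_1-z)\big).
\]
Then $(\partial_i\Phi)_z=\partial\Phi_z/\partial w_i$. By \eqref{eq:theta}, $\Phi_z$ is invariant under translation by $(\lambda,\overline\lambda)$ for $\lambda\in\Lambda$. Define
\[
\ell(\Phi):=\frac1\pi\sum_{z\in\mathcal Z}\kappa_z\ \mathrm{p.v.}\!\int_E\Phi_z(w,\overline w)\,d^2w,
\]
where $d^2w$ is Lebesgue measure and the principal value removes shrinking discs centered at $0$ and $z$.

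\begin{lemma}\label{lem:Stokes}
The principal values exist. For $\Psi\in\cA$, we have
\begin{equation}\label{eq:Stokes}
\ell(\partial_1\Psi)=-\sum_z\kappa_z\Res_{w_2=\overline z}\Psi_z(z,w_2),\qquad
\ell(\partial_2\Psi)=-\sum_z\kappa_z\Res_{w_1=0}\Psi_z(w_1,0).
\end{equation}
Moreover, $\ell(f_a\overline f_b)=c^{b-1}e_{a,b}(\chi)$ if $a,b\ge1$ and $a+b\ge3$.
\end{lemma}
\begin{proof}
Near $0$, the integrand is a convergent series $\sum x_{ij}w^i\overline w^j$ with $j\ge0$ and $i$ bounded below. Only the terms with $i=j$ contribute to integrals over annuli, so
\begin{equation}\label{eq:pv}
\frac1\pi\,\mathrm{p.v.}\!\int_{|w|\le r}\Phi_z(w,\overline w)\,d^2w=\sum_{i\ge0}x_{ii}\frac{r^{2i+2}}{i+1}.
\end{equation}
The same holds near $z$, with the roles of $i$ and $j$ exchanged. By Stokes' theorem, the term for $z$ in $\ell(\partial_2\Psi)$ is the limit of $-\frac{\kappa_z}{2\pi i}\oint\Psi_z\,dw$ over the two small circles. Only $(i,j)=(-1,0)$ survives, and this occurs only at $0$. The case of $\partial_1$ is symmetric. Finally, the integrand for $f_a\overline f_b$ is $f_a(w)\overline{f_b(w-z)}$ with $U=Z^*$. By Lemma \ref{lem:f} (3), its integral is a continuous function of $z$ with the absolutely convergent Fourier series $\frac\pi c\sum_{\lambda\ne0}\langle z,\lambda\rangle\lambda^{-a}\overline\lambda^{-b}$.
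\end{proof}

We next separate these values from the algebraic part of $\ell$. The functions
\begin{equation}\label{eq:V}
V_1:=U_1-Z(v_1)+cv_2,\qquad V_2:=U_2-\overline Z(v_2)+cv_1
\end{equation}
are annihilated by $\partial_1$ and $\partial_2$. Let $\widetilde\Phi$ be $\Phi$ written in the variables $v_1,v_2,V_1,V_2$. Define linear forms $\rho_{a,b}$ and $\ell_0$ on $\cA$ by
\[
\Res_{v_1=0}\Res_{v_2=0}\widetilde\Phi=\sum_{a,b\ge1}\rho_{a,b}(\Phi)\frac{V_1^{a-1}V_2^{b-1}}{(a-1)!(b-1)!},
\qquad\ell=\ell_0+\sum_{a,b\ge1}\ell(f_a\overline f_b)\rho_{a,b}.
\]
The $\rho_{a,b}$ vanish on $\partial_1\cA+\partial_2\cA$, so $\ell_0$ also satisfies \eqref{eq:Stokes}. By Lemma \ref{lem:f} (1), the $\rho_{a,b}$ are dual to the $f_a\overline f_b$ with $a,b\ge1$, so $\ell_0$ vanishes on these elements.

\begin{lemma}\label{lem:arith}
The values of $\ell_0$ and of the $\rho_{a,b}$ on the monomials of $\cA(32n,32s,32t)$ form a moderate set of Laurent polynomials in $c$ over $K$, with exponents $O(s)$.
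\end{lemma}
\begin{proof}
For $\rho_{a,b}$, this follows from Lemma \ref{lem:mod} (1). To treat $\ell_0$, write a monomial as $\phi\psi$ with $\phi\in\cO[U_1]$ and $\psi\in\overline\cO[U_2]$, and put $r:=32s+1$. Write $\phi=D_1^r\phi'+\phi''$ and $\psi=D_2^r\psi'+\psi''$ as in Lemma \ref{lem:mod} (2). We have
\[
(D_1^r\phi')\psi=\partial_1\sum_{i<r}\big(D_1^{r-1-i}\phi'\big)\left(c\frac\partial{\partial U_2}\right)^i\psi,
\]
and similarly for $\phi''D_2^r\psi'$. By Lemma \ref{lem:f} (2), the remaining term $\phi''\psi''$ is a moderate combination of products $D_1^kf_a\cdot D_2^l\overline f_b$ with $a,b,k,l\ll s$. Modulo $\partial_1\cA+\partial_2\cA$, such a product equals $c^{k+l}f_{a-l}\overline f_{b-k}$. We also have $cf_0\overline f_b=-\partial_1\overline f_{b+1}$ and $cf_a\overline f_0=-\partial_2f_{a+1}$. These relations do not depend on $n$.

Thus $\phi\psi=\partial_1\Psi_1+\partial_2\Psi_2$ modulo the $f_a\overline f_b$ with $a,b\ge1$, where the $\Psi_i\in\cA(Cn,Cs,Cs)$ are moderate and have exponents $O(s)$ in $c$. Now apply \eqref{eq:Stokes}. In $\Psi_z(w_1,0)$ we have $v_2=-\overline z$, $U_1=Z(w_1)$, and $U_2=-\overline{Z^*(z)}-cw_1$. Hence Lemma \ref{lem:mod} (1) shows that the residues have the required form. The other residues are treated in the same way.
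\end{proof}

\section{A zero estimate}\label{sec:zero}

We now show that \eqref{eq:Stokes} alone forces a linear form to be non-degenerate, whatever its values on the $f_a\overline f_b$ may be.

\begin{proposition}\label{prop:zero}
Let $n$ be sufficiently large in terms of $s$. Let $\ell':\cA\to\C$ be any linear form satisfying \eqref{eq:Stokes}, and let $\Phi\in\cA(n,s,t)$ be non-zero. Then $\ell'(\Phi g)\ne0$ for some $g\in\cA(31n,31s,31t)$.
\end{proposition}
\begin{proof}
Assume the contrary. Let $S:=E\times\overline E$ and $W:=S\times\mathbb P^1\times\mathbb P^1$, with projection $\mathrm{pr}:W\to S$. Let $\cL$ be the ample sheaf with $H^0(\cL^k)=\cA(2kn,2ks,2kt)$. The $\partial_i$ raise pole orders by at most $2$ and do not raise degrees in $U_1,U_2$, so they map $\cL^k$ to $\cL^{k+1}$.

\smallskip\noindent\emph{Step 1: An ideal annihilated by $\ell'$.}
Put $\mu:=(s+1)(t+1)$ and
\[
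\Phi_0:=\Phi\prod_{z\in\mathcal Z}\big(\wp(v_1)-\wp(z)\big)^\mu\big(\overline\wp(v_2)-\overline\wp(\overline z)\big).
\]
Let $\Phi_i\in H^0(\cL)$ run through the elements $U_1^aU_2^b\partial_1^j\Phi_0$ with $a\le s$, $b\le t$, and $j<\mu$. They vanish identically on $v_1=z$ and on $v_2=-\overline z$. By \eqref{eq:Stokes}, we may therefore move $\partial_1^j$ from $\Phi_0$ to the other factor without boundary terms. It follows that $\ell'$ vanishes on every $\Phi_iH^0(\cL^{15})$. Define $\fa$ and $\cJ_m$ from the $\Phi_i$. By Lemma \ref{lem:J} (3),
\begin{equation}\label{eq:kill}
\ell'\big(H^0(\cJ_5\cL^{16})\big)=0.
\end{equation}

\smallskip\noindent\emph{Step 2: A curve outside which $1\in\fa\cL$.}
Let $\mathcal R$ be the local ring of $S$ along the curve $v_2=0$. It is a discrete valuation ring containing $\C(E)$, and $\partial_1$ preserves both $\mathcal R$ and its maximal ideal. Let $\mathcal M:=\sum_{j\ge0}\mathcal R\,\partial_1^j\Phi_0$. The poles along $v_2=0$ are bounded, so $\mathcal M$ is free of rank at most $\mu$. Its reduction modulo the maximal ideal is a differential module generated by $\Phi_0$, and hence is spanned by the first $\mu$ derivatives. By Nakayama's lemma, the $\partial_1^j\Phi_0$ with $j<\mu$ generate $\mathcal M$.

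The finite-dimensional space $\sum_j\C(E)\partial_1^j\Phi_0\subset\mathcal M$ is stable under $\partial/\partial U_1$ and $\partial/\partial U_2$. Indeed, after extending scalars to meromorphic functions of $v_1\in\C$, it is spanned by its elements annihilated by $\partial_1$. These are polynomials in $U_1-Z(v_1)$ and $U_2+cv_1$ with coefficients independent of $v_1$. The substitution $v_1\mapsto v_1+\lambda$ preserves the space of these elements, and acts on it as the translation of $(U_1,U_2)$ by $(-c\overline\lambda,c\lambda)$. Such translations are Zariski dense in $\C^2$, which proves the claim.

By Taylor's formula, each coefficient of $\Phi_0$ as a polynomial in $U_1,U_2$ now lies in $\sum_i\mathcal R\Phi_i$. A non-zero coefficient cannot vanish along $v_2=0$, because as a function of $v_2$ it has no other poles. Thus its inverse lies in $\mathcal R$, and $1\in\sum_i\mathcal R\Phi_i$. Hence there is a curve $\Gamma\subset S$, not containing the curve $v_2=0$, such that $1$ is a section of $\fa\cL$ over $S\setminus\Gamma$. Fix $z_0\in\mathcal Z$ and put $P_0:=(z_0,0)\in S$. We may assume that $P_0\in\Gamma$.

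\smallskip\noindent\emph{Step 3: A relation among residues.}
By Lemma \ref{lem:J} (4), the operator $d:=dv_1\,\partial_1+dv_2\,\partial_2$ defines a complex of analytic sheaves on $W$,
\[
\cC:\qquad\cL^{14}/\cJ_{13}\cL^{14}\longrightarrow\big(\cL^{15}/\cJ_9\cL^{15}\big)^{\oplus2}\longrightarrow\cL^{16}/\cJ_5\cL^{16}.
\]
By Lemma \ref{lem:J} (2) and GAGA, each class in the hypercohomology group $\mathbb H^1(W,\cC)$ is represented by a form $\Psi=\Psi_1dv_1+\Psi_2dv_2$ with $\Psi_i\in\cA$ and $\partial_1\Psi_2-\partial_2\Psi_1\in H^0(\cJ_5\cL^{16})$.

Restrict the substitution that defines $\Phi_z$ to $(w_1,w_2)=(z,\overline z+w)$ and to $(w_1,w_2)=(w,0)$. This gives holomorphic germs $\iota_z,\iota_z':(\C,0)\to W$, centered above $(z,0)$ and $(0,-\overline z)$, respectively. Pullback along these germs commutes with $d$ and annihilates $\fa$. Hence the residue of $\iota_z^*\Psi$ depends only on the class of $\Psi$ in the stalk of the cohomology sheaf $\mathcal H^1(\cC)$ at $\iota_z(0)$, and likewise for $\iota_z'$. By \eqref{eq:Stokes} and \eqref{eq:kill}, every class satisfies
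\begin{equation}\label{eq:rel}
\sum_z\kappa_z\big(\Res\iota_z^*\Psi-\Res\iota_z'^*\Psi\big)=0.
\end{equation}

\smallskip\noindent\emph{Step 4: A class that violates \eqref{eq:rel}.}
The local branches of $1,V_1,V_2$ in \eqref{eq:V} span a local system $\cV\supset\C$ on $S$. We claim that the map $H^2(\Gamma,\C)\to H^2(\Gamma,\cV)$ is zero. We may pass to a component of the normalization of $\Gamma$, where $H^2$ is the space of coinvariants. A loop with periods $(\lambda,\overline{\lambda'})\in\Lambda\times\overline\Lambda$ adds $c(\lambda-\lambda')$ to $V_2$. If $\lambda=\lambda'$ for all loops, then the harmonic form $dv_1-d\overline v_2$ has no periods on the component. It is then zero, which forces $dv_1=dv_2=0$ there. This is impossible. Thus $1$ vanishes in the coinvariants, as claimed.

The point $P_0$ is isolated in $\Gamma\cap\{v_2=0\}$. In a small neighborhood of $\Gamma$, the component $\Delta$ of $\{v_2=0\}$ through $P_0$ is therefore a divisor meeting $\Gamma$ only at $P_0$. Let $\cK$ be the complex of germs along $\Gamma$ of $\Omega_S^\bullet(\log\Delta)\otimes\cV$. Then $\mathcal H^0(\cK)=\cV|_\Gamma$, while $\mathcal H^1(\cK)$ is the skyscraper sheaf $\cV_{P_0}\,dv_2/v_2$. We obtain an exact sequence
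\[
\mathbb H^1(\Gamma,\cK)\longrightarrow\cV_{P_0}\longrightarrow H^2(\Gamma,\cV).
\]
The same sequence with $\C$ in place of $\cV$ shows that the image of $1\in\cV_{P_0}$ comes from $H^2(\Gamma,\C)$, and so vanishes. Hence there is a class in $\mathbb H^1(\Gamma,\cK)$ whose local class is $dv_2/v_2$ at $P_0$ and zero elsewhere.

The coefficients of a germ in $\cK$ are sections of $\cL$ over the preimage of an open subset of $S$, and so define sections of $\cC$. These vanish over $S\setminus\Gamma$, since there $\cL\subset\fa^{13}\cL^{14}$ by Step 2. Extension by zero therefore gives a morphism of complexes $\cK\to\mathrm{pr}_*\cC$ on $S$. For the image of our class in $\mathbb H^1(W,\cC)$, the residue along $\iota_{z_0}$ is $1$ and all other residues vanish. Now \eqref{eq:rel} gives $\kappa_{z_0}=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:L}}\label{sec:main}

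First we construct the auxiliary function.

\begin{proposition}\label{prop:aux}
There is a constant $\delta>0$, with $1/\delta\in\Z$, for which the following holds. Let $t/\log s$ be sufficiently large, and put $B:=\delta s\sqrt{t\log s}$. For every large $n$, there is a non-zero $\Phi\in\cA(n,s,t)$, whose coefficients are polynomials in $\Z[c]$ of degree at most $s$ and height at most $s^n$, such that every monomial $g\in\cA(31n,31s,31t)$ satisfies:
\begin{enumerate}
\item $\rho_{a,b}(\Phi g)=0$ if $a\le\delta s$ or $b\le\delta t$;
\item $|\ell(\Phi g)|\le e^{-Bn}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Phi$ have coefficients as stated. Expand $\widetilde\Phi$ in the terms $\varpi_1^{k_1}\varpi_2^{k_2}V_1^{a-1}V_2^{b-1}c^l$, where $\varpi_1,\varpi_2$ are the local parameters of $E,\overline E$. We have $k_1,k_2\ge-2n$ and $l\le3s$, and $\widetilde g$ has poles of order at most $32n$. Thus (1) holds if the coefficients with $k_1,k_2<32n$ vanish whenever $a\le\delta s$ or $b\le\delta t$. There are at most $C\delta n^2s^2t$ such coefficients. By Lemma \ref{lem:mod} (1), each takes at most $s^{Cn}$ values.

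For (2), put
\[
\Theta_z(w_1,w_2):=\theta(w_1)\,\overline\theta(w_2-\overline z)\,e^{-cw_1(w_2-\overline z)},\qquad\varphi_z:=\Theta_z^{2n}\Phi_z.
\]
By \eqref{eq:theta}, $\varphi_z$ is entire and invariant under all $(\lambda,\overline\lambda)$, and $|\varphi_z|\le s^n\exp(Cn(1+|w_1|^2+|w_2|^2))$. Hence it has an expansion
\[
\varphi_z(w_1,w_2)=\sum_{\lambda\in\Lambda}\widehat\varphi_z(\lambda)\,e^{c(w_1\overline\lambda-w_2\lambda)}.
\]
For any $x\in\C$, we may compute $\widehat\varphi_z(\lambda)$ on the torus $\{(w+x,\overline w)\}$. This bounds it by $s^n\exp(C_1n(1+|x|^2)-c\operatorname{Re}(x\overline\lambda))$ for some constant $C_1$. The choice $x=c\lambda/(2C_1n)$ gives
\begin{equation}\label{eq:Gauss}
|\widehat\varphi_z(\lambda)|\le s^{Cn}e^{-|\lambda|^2/(Cn)}.
\end{equation}
With a large constant $C_2$, we require that
\begin{equation}\label{eq:cond}
|\widehat\varphi_z(\lambda)|\le e^{-3Bn}\qquad\text{for }z\in\mathcal Z\text{ and }|\lambda|^2\le C_2Bn^2.
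\end{equation}

Since $B/\log s$ is large, \eqref{eq:Gauss} and \eqref{eq:cond} give $|\varphi_z|\le e^{-2Bn}$ on any fixed compact set. On a fixed compact set where $\Theta_z\ne0$, we then have $|\Phi_zg_z|\le e^{(C-2B)n}$. For a small fixed $r$, apply this to the torus $\{(w,\overline w)\}$ with the discs of radius $r$ around $0$ and $z$ removed. Apply it also to the products of circles of radius $2r$ centered at $(0,0)$ and $(z,\overline z)$. Cauchy's estimate and \eqref{eq:pv} then give (2).

It remains to satisfy these conditions. There are more than $n^2s^2t$ integer unknowns, and so more than $s^{n^3s^2t}$ choices with all unknowns in $[0,s^n]$. Condition \eqref{eq:cond} involves $\ll Bn^2$ numbers of modulus at most $s^{Cn}$. Divide the range of each into squares of diameter $e^{-3Bn}$. Taking the conditions for (1) into account, we obtain at most
\[
s^{C\delta n^3s^2t}\,e^{CB^2n^3}\le s^{2C\delta n^3s^2t}
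\]
boxes, with $C$ independent of $\delta$. If $\delta$ is small, then two choices lie in the same box. Their difference is non-zero because $c$ is transcendental, and it has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $t/\log s$ be large. Let $\xi_1=1,\xi_2,\dots,\xi_\nu$ be a basis of the $K$-span of $1$ and the $e_{a,b}(\chi)$ with
\begin{equation}\label{eq:box}
\delta s<a\le32s+1,\qquad\delta t<b\le32t+1.
\end{equation}
Write $e_{a,b}(\chi)=\sum_ix_{a,b,i}\xi_i$ with $x_{a,b,i}\in K$. Summing over \eqref{eq:box}, put
\[
\ell_1:=\ell_0+\sum_{a,b}x_{a,b,1}c^{b-1}\rho_{a,b},\qquad\ell_i:=\sum_{a,b}x_{a,b,i}c^{b-1}\rho_{a,b}\quad(i\ge2).
\]
For $\Phi$ and $g$ as in Proposition \ref{prop:aux}, part (1) of that proposition and Lemma \ref{lem:Stokes} give $\ell(\Phi g)=\sum_i\ell_i(\Phi g)\xi_i$. By Lemma \ref{lem:arith}, after multiplication by a common denominator and a power of $c$, the $\ell_i(\Phi g)$ become $Q_{g,i}(c)$ with $Q_{g,i}\in\fo_K[T]$. This matrix satisfies hypotheses (1) and (2) of Proposition \ref{prop:crit} with $\alpha=c$, $R=1$, $d\ll s$, $h\ll\log s$, and $B/2$ in place of $B$.

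Suppose that $(1,y_2,\dots,y_\nu)\in K(T)^\nu$ lies in its kernel. Then $\ell':=\ell_1+\sum_{i\ge2}y_i(c)\ell_i$ satisfies \eqref{eq:Stokes} and vanishes on all $\Phi g$, contrary to Proposition \ref{prop:zero}. Thus hypothesis (3) holds as well, and
\[
\nu^2\gg\frac B{s\log s}\gg\left(\frac t{\log s}\right)^{\frac12}.
\]
The dimension over $\Q$ is at least $\nu$. Replacing $(s,t)$ by $(s/\delta,t/\delta)$ gives the theorem if $t/\log s$ is large. In the remaining cases it is trivial once $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:L}]
Let $F$ be the CM field, with discriminant $d_F$, and let $\mathfrak f$ be the conductor of $\psi$. The lattice $\Lambda:=\Omega\fo_F$ is commensurable with the period lattice, and hence algebraic. For an ideal $\mathfrak b$ prime to $\mathfrak f$, the number $\psi(\mathfrak b)$ generates $\mathfrak b$, and these numbers form a union of residue classes modulo $\mathfrak f$. Let $\chi$ be the indicator function of the set of all $\Omega\psi(\mathfrak b)$. For $a>b\ge1$, we have
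\[
e_{a,b}(\chi)=\left(\frac{\sqrt{|d_F|}}2\right)^b\frac1{\pi^b\Omega^{a-b}}\sum_{(\mathfrak b,\mathfrak f)=1}\frac{\overline\psi(\mathfrak b)^{a-b}}{N(\mathfrak b)^a}.
\]
Since $E$ is defined over $\Q$, the characters $\psi^k$ and $\overline\psi^k$ have the same $L$-function. The missing Euler factors lie in $F$. Hence $e_{a,b}(\chi)$ is a multiple of $L^*(a-b,a)$ by an element of the field $F(i)$, which has degree at most $4$.

The first claim follows from Theorem \ref{thm:main} for the pair $(\lfloor s/C\rfloor,\lfloor s/(2C^2)\rfloor)$. For the second, take $t$ to be a sufficiently large constant multiple of $\log s$, so that the dimension exceeds $4$, and let $s\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:Eichler}}\label{sec:Eichler}

In this section, $\Lambda$ is any algebraic lattice. Fix $\omega\in\Lambda\setminus\{0\}$ and $\upsilon\in\{1,i\}$ with $\upsilon\Lambda=\Lambda$. A \emph{periodic path} is a piecewise smooth map $\gamma:\R\to\C\setminus\Lambda$ with $\gamma(x+1)=\gamma(x)+\lambda$, for a fixed $\lambda\in\{\pm\omega,\pm\upsilon\omega\}$. Along $\gamma$ there is a unique sequence of analytically continued $\lambda$-periodic functions $F_0,F_1,\dots$ such that $\wp-F_0$ is a constant $A(\gamma)$ and $F_{a+1}'=F_a$. Indeed, the periodicity of $F_{a+1}$ determines the constant in $F_a$. We write $F_a(\gamma)$ for the value of $F_a$ at $\gamma(0)$.

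\begin{theorem}\label{thm:paths}
Let $\gamma$ run through a finite non-empty family of periodic paths with $\wp(\gamma(0))$ algebraic. As $s\to\infty$, the numbers $\sum_\gamma F_a(\gamma)$ with $1\le a\le s$ span a space of dimension $\gg s^{\frac1{10}-\varepsilon}$ over $\Q$.
\end{theorem}

We may assume that the point $P_\gamma\in E$ given by $\gamma(0)$ is defined over $K$. Let $\mathcal B:=\cO[u]\otimes_K\C$ with $Du:=1$, and let $\mathcal B(n,s)$ be spanned by the monomials $p_mu^j$ with $m\le n$ and $j\le s$. For a polynomial $M(x)$, put
\[
\square_TM:=M(0)-M(T)-M(\upsilon T)+M\big((1+\upsilon)T\big).
\]
We need the one-variable case of the zero estimate.

\begin{lemma}\label{lem:zero1}
Let $n$ be sufficiently large in terms of $s$. Let $\ell':\mathcal B\to\C$ be linear with $\ell'(D\Psi)=\sum_\gamma\square_\omega\Psi(P_\gamma,\cdot)$ for all $\Psi$, and let $\Phi\in\mathcal B(n,s)$ be non-zero. Then $\ell'(\Phi g)\ne0$ for some $g\in\mathcal B(21n,21s)$.
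\end{lemma}
\begin{proof}
Assume the contrary. On $W:=E\times\mathbb P^1$, take $\cL$ with $H^0(\cL^k)=\mathcal B(2kn,2ks)$. Put $\Phi_0:=\Phi\prod_\gamma(X-X(P_\gamma))^{s+1}$ and $\Phi_j:=D^j\Phi_0$ for $j\le s$. These vanish on the fibers over the $P_\gamma$. As in Step 1 of Section \ref{sec:zero}, $\ell'$ vanishes on $H^0(\cJ_5\cL^{11})$.

The $\C(E)$-span of the $\Phi_j$ is stable under $D$. A monic element $u^d+fu^{d-1}+\cdots$ of least degree in it is annihilated by $D$. Since $Df=-d$ has no solution in $\C(E)$ for $d\ge1$, this element is $1$. Thus $1\in\fa\cL$ outside finitely many fibers.

Near the fiber over one point $P_{\gamma_0}$, consider the function $(u-w+\gamma_0(0))^2$, which is annihilated by $D$. It extends by zero to a section of $\cL^{10}/\cJ_9\cL^{10}$, and this lifts to some $\Psi\in\mathcal B$. Then $D\Psi\in H^0(\cJ_5\cL^{11})$, so $\ell'(D\Psi)=0$. But $\Psi(P_\gamma,x)$ equals $x^2$ if $P_\gamma=P_{\gamma_0}$ and $0$ otherwise, while $\square_\omega x^2=2\upsilon\omega^2\ne0$. This is a contradiction.
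\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:paths}]
By \eqref{eq:dR} and induction on the degree in $u$, each $\Phi\in\mathcal B$ can be written as $D\Psi+\rho(u)X$, with $\rho\in\C[u]$ unique and $\Psi\in\mathcal B$ unique up to a constant. For the monomials $p_mu^j$ of $\mathcal B(22n,22s)$, the elements $\Psi$ and $\rho$ can be chosen to form a moderate set. To see this, write $p_m=D^{j+1}\phi'+\phi''$ by Lemma \ref{lem:mod} (2), integrate $u^jD^{j+1}\phi'$ by parts, and note that $\phi''u^j$ lies in a finite-dimensional space independent of $n$. Define
\[
M_\gamma(\Phi;x):=\Psi(P_\gamma,x)+A(\gamma)\int_0^x\rho(u)\,du+\sum_{j\ge0}(-1)^j\rho^{(j)}(x)F_{j+1}(\gamma),
\qquad\ell_T(\Phi):=\sum_\gamma\square_TM_\gamma(\Phi;\cdot).
\]
Let $\lambda$ be the period of $\gamma$. For $b\in\Lambda$ and $k\in\Z$, integration by parts gives
\[
M_\gamma(\Phi;b+k\lambda)-M_\gamma(\Phi;b)=\int_{b+\gamma|_{[0,k]}}\Phi\big(w,w-\gamma(0)\big)\,dw.
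\]
Hence $\ell_{k\omega}(\Phi)$ is a signed sum of two such integrals for each $\gamma$.

Let $s$ be large and put $R:=\lfloor s^{2/5}\rfloor$. For $k\le R$, these paths lie in a disc $|w|\le\varrho$ with $\varrho\ll R$, and on them $|\sigma(w)|\ge e^{-CR^2}$. Consider $\Phi_T\in\mathcal B(n,s)[T]$ of degree at most $s$ in $T$, with integer coefficients of modulus at most $s^n$. For each $\gamma$ and $1\le k\le R$, the function
\[
\sigma(w)^n\,\Phi_{k\omega}\big(w,w-\gamma(0)\big)=\sum_{j\ge0}a_j(w/\varrho)^j
\]
is entire and bounded by $e^{CR^2n}$ on $|w|\le3\varrho$. Thus $|a_j|\le e^{CR^2n-j}$. Put $N:=C_3R^2n$ with a large constant $C_3$, and require that $|a_j|\le e^{-N}$ for $j<N$. These conditions give at most $e^{CRN^2}\le e^{C's^2n^2}$ boxes, with $C'$ independent of $s$ and $n$, while there are more than $s^{s^2n^2}$ choices with non-negative coefficients. Hence some $\Phi_T\ne0$ satisfies them all. For every monomial $g\in\mathcal B(21n,21s)$, we then have
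\[
|\ell_{k\omega}(\Phi_{k\omega}g)|\le e^{-R^2n}\qquad(1\le k\le R).
\]

Let $\xi_1=1,\xi_2,\dots,\xi_\nu$ be a basis of the $K$-span of $1$, $\sum_\gamma A(\gamma)$, and the $\sum_\gamma F_a(\gamma)$ with $1\le a\le22s+1$. Express these numbers in the basis, and count the terms $\Psi(P_\gamma,x)$ with $\xi_1$. After clearing denominators, $\ell_T(\Phi_Tg)$ becomes $\sum_iQ_{g,i}(T)\xi_i$. Hypotheses (1) and (2) of Proposition \ref{prop:crit} hold with $\alpha=\omega$, $d\asymp s$, $h\ll\log s$, and $B=R^2/2$.

The number $\omega$ is transcendental, so $\Phi_\omega\ne0$. A kernel vector with first coordinate $1$, evaluated at $T=\omega$, would give a linear form contradicting Lemma \ref{lem:zero1}. Thus hypothesis (3) holds, and $\nu^2\gg R^{3-\varepsilon}/(s\log s)\gg s^{\frac15-\varepsilon}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Eichler}]
Put $\omega:=2\pi i\eta(\tau)^2$ and $\Lambda:=\omega(\Z+\Z\tau)$. The invariants of $\Lambda$ are rational multiples of $j(\tau)^{1/3}$ and $(j(\tau)-1728)^{1/2}$, so $\Lambda$ is algebraic. On the strip $0<\operatorname{Im}(w/\omega)<v$, consider the $\omega$-periodic functions
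\[
F_a(w):=\eta(\tau)^{2a-4}\,\cE_{2-a}(w/\omega;\tau)\qquad(a\ge0).
\]
We have $F_{a+1}'=F_a$, and the Fourier expansion of $\wp$ shows that $\wp-F_0$ is constant. For $z\ne0$, choose a path $\gamma_z$ of period $\omega$ with $\gamma_z(0)=\omega z$ which lies in the strip, except at the points $\gamma_z(\Z)$ if $y=0$. Then $F_a(\gamma_z)=\eta(\tau)^{2a-4}\cE_{2-a}(z;\tau)$ for $a\ge3$, by continuity if $y=0$.

If $\zeta\Lambda=\Lambda$, then uniqueness gives $F_a(\zeta\gamma)=\zeta^{a-2}F_a(\gamma)$. Applying Theorem \ref{thm:paths} to $\gamma_z$ and $-\gamma_z$ removes the odd $a$ and proves the theorem for $z\ne0$.

For $z=0$, use the paths $\pm\gamma_{z'}$ with $z'\in\{\frac12,\frac\tau2,\frac{1+\tau}2\}$. The defining series gives
\[
\sum_{z'}\cE_{2-a}(z';\tau)=\big(2^{2-a}-1\big)\,\cE_{2-a}(0;\tau)\qquad(a\ge3),
\]
and the claim follows. If $\tau=i$, then we take $\upsilon=i$ and add the paths $\pm i\gamma_{z'}$. This leaves only $a\equiv2\pmod4$, that is, even $k$.
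\end{proof}

\section{Concluding Remarks}\label{sec:end}

We end with some questions that the method leaves open.
\begin{enumerate}
\item In Corollary \ref{cor:L}, both $k$ and $m$ vary. Are infinitely many of the numbers $L(E,m)/(\pi^{m-1}\Omega)$ irrational? Similarly, the completions $\widehat\cE_{2-a}$ themselves correspond, after conjugation, to $b=1$, whereas Theorem \ref{thm:main} needs $b$ to be of size at least $\log a$.
\item The normalization by periods is essential to the proofs, which allow only one transcendental number in the coefficients. For the same reason, Theorem \ref{thm:main} is restricted to CM lattices. Can either restriction be removed?
\item Elliptic modular graph forms are multiple integrals over $E$ of products of functions such as those in Lemma \ref{lem:f}. It would be interesting to extend Theorem \ref{thm:main} to their values at CM points.
\end{enumerate}

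\end{document}
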